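\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Kl}{\operatorname{Kl}}
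\newcommand{\Gal}{\operatorname{Gal}}

\title{Norms of ideals in large arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field of degree $d\geq 4$. We prove that the coefficients of every Hecke $L$-function of $F$ have an exponent of distribution, to squarefree moduli, larger than the standard value $2/(d+1)$. This covers cuspidal $L$-functions of every degree $d\geq4$ over $\Q$. The proof rests on a bound for trace functions modulo $q$ summed over the values of a norm form, which is non-trivial for boxes of side $q^{1/4+1/(4d)+\epsilon}$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Norms of ideals in arithmetic progressions}
Let $F$ be a number field of degree $d\geq2$, with ring of integers $\OO$, and let $\Delta$ be the absolute value of its discriminant. We write $\N$ for the norm of an element or of an ideal. Given a unitary Hecke character $\xi$ of $F$ modulo $\ff$, extended by zero to the integral ideals not coprime to $\ff$, we put
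$$
\lambda_\xi(n)=\sum_{\N\fa=n}\xi(\fa).
$$
These are the coefficients of an $L$-function of degree $d$ over $\Q$. For trivial $\xi$ they count the ideals of norm $n$. If $F/\Q$ is cyclic and the $d$ Galois conjugates of $\xi$ are distinct, they come from a cuspidal automorphic representation of $\mathrm{GL}_d$ over $\Q$ (see \cite{AC}). Our subject is the size of
$$
E(X,q,a)=\sum_{\substack{n\leq X\\ n\equiv a\ (\mathrm{mod}\ q)}}\lambda_\xi(n)-\frac1{\varphi(q)}\sum_{\substack{n\leq X\\ (n,q)=1}}\lambda_\xi(n)
$$
for an individual large modulus $q$.

For an $L$-function of degree $d$, the functional equation and Deligne's bound for hyper-Kloosterman sums show that a smoothed version of this difference is $O(X^\epsilon q^{(d-1)/2})$. One saves a power of $X$ over $X/q$ in the range
\begin{equation}\label{standard}
q\leq X^{\frac2{d+1}-\epsilon}.
\end{equation}
Kowalski, Lin and Michel \cite[\S1.1]{KLM} call $2/(d+1)$ the \emph{standard level of distribution} and ask whether it can be enlarged. In small degree, the known positive answers use a factorization of the $L$-function. This is so for the ternary divisor function \cite{FI}, for the convolution of $1$ with the coefficients of a modular form \cite{KMS}, and for Rankin--Selberg coefficients, where \cite{KLM} obtains $2/5+1/260$ (see \cite{Zhu} for prime power moduli).

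We answer the question for all Hecke $L$-functions of degree at least four, whether or not they factor.

\begin{thm}\label{main}
Suppose that $d\geq4$. Let $m>d/(d-3)$ be an integer and define $\theta>2/(d+1)$ by
\begin{equation}\label{theta}
\frac1\theta=\frac{d+1}2-\frac{m(d-3)-d}{4m\,(m(d+1)-1)}.
\end{equation}
For every $\epsilon>0$ there is $\delta=\delta(d,m,\epsilon)>0$ such that
$$
E(X,q,a)\ll_{F,\xi,m,\epsilon}\frac{X^{1-\delta}}q
$$
for all $X\geq2$, all squarefree $q\leq X^{\theta-\epsilon}$ coprime to $\Delta\N\ff$, and all $a$ coprime to $q$.
\end{thm}

The first values of $\theta$ are as follows.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
d&4&5&6&7&8&9\\ \hline
m&8&5&4&4&3&3\\
\theta&\frac{312}{779}&\frac{116}{347}&\frac{72}{251}&\frac{496}{1975}&\frac{312}{1397}&\frac{116}{577}
\end{array}
$$
To our knowledge, no cuspidal $L$-function of any of these degrees was known to pass \eqref{standard} with a power saving for prime moduli. The same goes for the zeta function of a general field of degree $5\leq d\leq 9$.

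In high degree there is another way past \eqref{standard}, which is to detect the congruence by Dirichlet characters and bound each twisted $L$-function individually. The Weyl bound for Hecke $L$-functions of cube-free conductor, proved over totally real fields in \cite{BFW} (see also \cite{Nel}), leads to the exponent $3/(d+6)$. This exceeds the standard level only when $d\geq10$, and it is then also larger than our $\theta$. For $\xi$ of finite order, the zero-free half-plane $\Re s>7/8$ in the recent preprint \cite{Liu} gives the exponent $1/8$, which exceeds the standard level when $d\geq16$. Thus the main interest of Theorem \ref{main} lies in the degrees shown in the table, which neither of these results reaches.

\subsection{Sums of trace functions over norms}
Write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. For a prime $p$ and $n\in\F_p^\times$, let
$$
\Kl_r(n;p)=p^{-\frac{r-1}2}\sum_{x_1\cdots x_r=n}e_p(x_1+\dots+x_r),
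$$
and set $\Kl_r(0;p)=0$. Poisson summation converts $E(X,q,a)$ into a sum of $\Kl_d$ over the norms of about $q^d/X$ algebraic integers. At the edge of \eqref{standard} these fill a box of side $q^{1/2-1/(2d)}$, which is too small for completion to be of use.

We treat such sums for a wide class of functions. Let $\cF$ be an $\ell$-adic sheaf on $\A^1_{\F_p}$, where $\ell\neq p$ and $\overline{\Q}_\ell$ is identified with $\C$. We call $\cF$ \emph{admissible} if it is the extension by zero of a lisse sheaf on a dense open set which is pure of weight $0$, is geometrically irreducible, and has an infinite geometric monodromy group. Its conductor is the sum of its rank, the number of points of $\mathbb{P}^1$ outside that open set, and the Swan conductors at these points. Its trace function is denoted by $t_\cF$.

For $q$ squarefree, a function $K:\Z/q\Z\to\C$ is called \emph{$c$-admissible} if $K=\prod_{p\mid q}K_p$, where $K_p:\F_p\to\C$ satisfies
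\begin{equation}\label{admissible}
|K_p(n)-t_{\cF_p}(n)|\leq c\,p^{-(d+1)/2}\qquad(n\in\F_p)
\end{equation}
for an admissible sheaf $\cF_p$ of conductor at most $c$. The tolerance in \eqref{admissible} will absorb a secondary term in Section \ref{proofmain}. Such a function satisfies $K\ll_{c,\epsilon}q^\epsilon$, and $n\mapsto K(un)$ is again $c$-admissible when $(u,q)=1$.

By \cite[Theorem 4.1.1]{GKM}, for $r\geq2$ the sum $\Kl_r(\,\cdot\,;p)$ is the trace function of an admissible sheaf of conductor $r+3$. Its monodromy group is infinite because the local monodromy at $0$ is a non-trivial unipotent.

For an integer $m\geq1$, we use throughout the notation
\begin{equation}\label{parameters}
D=d+1,\qquad l=mD,\qquad \kappa=\frac{d+1}4+\frac d{4m}.
\end{equation}
If $\bm\omega=(\omega_1,\dots,\omega_d)$, we write $\bm x\cdot\bm\omega=x_1\omega_1+\dots+x_d\omega_d$.

\begin{thm}\label{box}
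Let $\bm\omega\in\OO^d$ be a basis of $F$ over $\Q$. Let $q$ be squarefree and coprime to the discriminant of $\bm\omega$, and let $K$ be $c$-admissible modulo $q$. If $\alpha_0\in\OO$ and $1\leq H_1,\dots,H_d\leq H\leq q^{1/2}$, then
$$
\sum_{1\leq x_1\leq H_1}\cdots\sum_{1\leq x_d\leq H_d}K\big(\N(\alpha_0+\bm x\cdot\bm\omega)\big)\ll q^\epsilon H^d\left(\frac{q^\kappa}{H^d}\right)^{1/l}
$$
for every $m\geq1$ and $\epsilon>0$. The implied constant depends only on $\bm\omega$, $c$, $m$ and $\epsilon$.
\end{thm}

With $m$ large, this saves a power of $q$ once $H\geq q^{1/4+1/(4d)+\epsilon}$. In terms of ideals it takes the following form.

\begin{thm}\label{twist}
For every $\epsilon>0$ there is $\delta=\delta(d,\epsilon)>0$ such that
$$
\sum_{n\leq X}\lambda_\xi(n)K(n)\ll_{F,\xi,c,\epsilon}Xq^{-\delta}
$$
whenever $q$ is squarefree, $K$ is $c$-admissible modulo $q$ and $X\geq q^{(d+1)/4+\epsilon}$.
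\end{thm}

For a general $L$-function of degree $d$, the functional equation gives cancellation in such sums for $X\geq q^{d/2+\epsilon}$. For prime $q$, the exponent $d/2$ was lowered to $3/4$ for $\mathrm{GL}_2$ in \cite{FKM}, to $4/3$ for $\mathrm{GL}_3$ in \cite{KLMS}, and to $11/4$ for $\mathrm{GL}_3\times\mathrm{GL}_2$ in \cite{LMS}. As observed in \cite{KLM}, passing the standard level requires an exponent below $(d-1)/2$, and these three results stop short of it. We have $(d+1)/4<(d-1)/2$ exactly when $d\geq4$. For $d=3$ there is equality, so we do not settle the cuspidal case of degree three, which is also raised in \cite{KLM}.

The proof of Theorem \ref{box} uses the shift by $ab$ of Vinogradov, Burgess and Karatsuba. For multiplicative characters of norms this goes back to Davenport and Lewis \cite{DL}, and Konyagin \cite{Kon} reached boxes of side $p^{1/4+\epsilon}$. For functions that are not multiplicative it was developed in \cite{FI,FM,KMS} for sums of $K(mn)$, and by Nunes \cite{Nun} for $K(mn^2)$. We follow these works in treating the dilation factor as an additional variable. In our setting, the polynomial $\N(\alpha+aT)$ depends on the $2d$ coordinates of $\alpha$ and $a$, but has only $d+1$ coefficients. The shift therefore produces nearly $H^{2d}$ polynomials modulo $q$, and we show that $K$ oscillates along all but about $q^{(d+1)/2}$ polynomials of degree $d$.

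This last step needs square-root cancellation in $d+1$ variables. We obtain it by Xu's method of moments \cite{Xu}, which was applied to character sums at forms by Pierce and Xu \cite{PX} and extended to trace functions by Fouvry, Kowalski, Michel and Sawin \cite{FKMS}.

\section*{Structure of the article}

Section \ref{algebraic} bounds the dimension of the set of tuples of polynomials along which the pullbacks of an admissible sheaf are correlated. It also contains a lemma on counting points modulo a squarefree integer. In Section \ref{sums} we carry out the shift, estimate the resulting complete sums, and prove Theorems \ref{box} and \ref{twist}. Theorem \ref{main} is deduced in Section \ref{proofmain} by Poisson summation.

In the proofs, the $\epsilon$ in a factor $q^\epsilon$ is arbitrarily small and may change from line to line. We often use that $C^{\omega(q)}\ll q^\epsilon$ for fixed $C$, where $\omega(q)$ is the number of prime factors of $q$.

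\section{Algebraic preliminaries}\label{algebraic}

Fix a prime $p$ and an admissible sheaf $\cF$ on $\A^1_{\F_p}$. Let $G$ be its geometric monodromy group and $G^0$ the identity component. By Deligne \cite[Corollaire 1.3.9]{Del}, $G^0$ is semisimple, so it is its own commutator subgroup. The vectors fixed by $G^0$ form a subrepresentation of $G$. Since $\cF$ is geometrically irreducible and $G^0\neq1$, it follows that $G^0$ has no non-zero invariants or coinvariants on the generic stalk of $\cF$, nor on its dual.

We write $\cF^\vee$ for the dual sheaf, extended by zero. Over any finite extension $k$ of $\F_p$, its trace function is the complex conjugate of that of $\cF$.

The first lemma is of Goursat--Kolchin--Ribet type (compare \cite[\S1.8]{ESDE}). Its last step is Ribet's commutator argument.

\begin{lem}\label{split}
Let $L_0$ be a finitely generated extension of $\Fbar$, with algebraic closure $L$, and let $P_1,\dots,P_n\in L_0[T]$ be non-constant, where $n\geq2$. Let $\Gamma\subset G^n$ be the geometric monodromy group of $P_1^*\cF\oplus\dots\oplus P_n^*\cF$ on $\A^1_L$. Suppose that for each $j\geq2$ the elements $P_1$ and $P_j$ of $L_0(T)$ are algebraically independent over $\Fbar$. Then
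$$
\Gamma\supset G^0\times1\times\dots\times1.
$$
\end{lem}

\begin{proof}
Denote by $\Gal_E$ the absolute Galois group of a field $E$. The sheaf $P_j^*\cF$ corresponds to a homomorphism
$$
\rho_j:\Gal_{L_0(T)}\longrightarrow\Gal_{\Fbar(P_j)}\longrightarrow G,
$$
in which the second arrow has Zariski-dense image. The group $\Gamma$ is the closure of the image of the normal subgroup $\Gal_{L(T)}$ under $(\rho_1,\dots,\rho_n)$.

Fix $j\geq2$. Let $\Gamma_j'\subset\Gamma_j$ be the closures of the images of $\Gal_{L(T)}$ and $\Gal_{L_0(T)}$ under $(\rho_1,\rho_j)$, so that $\Gamma_j'$ is normal in $\Gamma_j$. By algebraic independence, $\Gal_{\Fbar(P_1,P_j)}$ maps onto $\Gal_{\Fbar(P_1)}\times\Gal_{\Fbar(P_j)}$. The extension $L_0(T)/\Fbar(P_1,P_j)$ is finitely generated, so the image of $\Gal_{L_0(T)}$ in this product has finite index. Hence
$$
\Gamma_j\supset G^0\times G^0.
$$
Moreover, $L(T)/L(P_1)$ is finite and $\Gal_{L(P_1)}$ maps onto $\Gal_{\Fbar(P_1)}$. The first projection of $\Gamma_j'$ therefore contains $G^0$.

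Given $g,h\in G^0$, choose $(g,g')\in\Gamma'_j$. Its commutator with $(h,1)\in\Gamma_j$ is $([g,h],1)$, and this lies in $\Gamma_j'$ by normality. Thus $\Gamma_j'\supset G^0\times1$.

For $J\subset\{2,\dots,n\}$, let $G_J$ be the group of first coordinates of those elements of $\Gamma$ whose coordinates in $J$ are trivial. As $\Gamma$ projects onto $\Gamma'_j$, we have shown that $G_{\{j\}}\supset G^0$. Since $G_{J\cup J'}\supset[G_J,G_{J'}]$, induction gives $G_{\{2,\dots,n\}}\supset G^0$.
\end{proof}

Let $\cP=\mathbb{G}_m\times\A^d$ be the space of polynomials of degree $d$ with invertible leading coefficient. It has dimension $D$. For a finite extension $k/\F_p$ and $\bm P\in\cP(k)^{2m}$, put
$$
\mathcal T(\bm P;k)=\sum_{b\in k}\prod_{j=1}^m t_\cF(P_j(b);k)\,\overline{t_\cF(P_{j+m}(b);k)}.
$$

\begin{lem}\label{onevariable}
We have $\mathcal T(\bm P;k)\ll|k|^{1/2}$ for all but $O(|k|^{mD})$ tuples $\bm P\in\cP(k)^{2m}$. The implied constants may depend on $p$, $\cF$, $d$ and $m$, but not on $k$.
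\end{lem}

\begin{proof}
The summand is the trace function of a sheaf $\cG$ of weights $\leq0$ on $\cP^{2m}\times\A^1$, namely a tensor product of pullbacks of $\cF$ and $\cF^\vee$. Let $\pi$ be the projection to $\cP^{2m}$, and let $\mathcal E$ be the set of points where $R^2\pi_!\cG$ has a non-zero stalk. The sheaves $R^i\pi_!\cG$ are constructible. Hence $\mathcal E$ is constructible, and the trace formula and Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{Del} give $\mathcal T(\bm P;k)\ll|k|^{1/2}$ outside $\mathcal E$. It suffices to prove that $\dim\mathcal E\leq mD$.

Take an irreducible component of the closure of $\mathcal E$ over $\Fbar$, with function field $L_0$. Its generic point belongs to $\mathcal E$. It is a tuple $(P_1,\dots,P_{2m})$ of polynomials whose coefficients generate $L_0$. By proper base change, the stalk of $R^2\pi_!\cG$ at this point is, up to a twist, the space of coinvariants of the group $\Gamma$ of Lemma \ref{split} on
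$$
\bigotimes_{j=1}^mP_j^*\cF\otimes P_{j+m}^*\cF^\vee.
$$
This space is non-zero, so $\Gamma$ does not contain the copy of $G^0$ in any one factor of $G^{2m}$. By Lemma \ref{split}, each $P_j$ is algebraically dependent over $\Fbar$ with some $P_{j'}$, $j'\neq j$.

Algebraic dependence is an equivalence relation among transcendental elements. It divides the $2m$ indices into classes of size at least two, so there are at most $m$ classes. Let $j$ and $j'$ be in the same class, and let $E$ be the algebraic closure in $L$ of the field generated over $\Fbar$ by the coefficients of $P_j$. Then $P_{j'}$ is algebraic over $E(T)$. This field is algebraically closed in $L(T)$, whence $P_{j'}\in E[T]$. Each class thus contributes at most $D$ to the transcendence degree of $L_0$, and the lemma follows.
\end{proof}

The next lemma is a version of the Schwartz--Zippel bound. By the degree of a closed subvariety we mean the sum of the degrees of its geometric irreducible components.

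\begin{lem}\label{counting}
Let $q$ be squarefree. For each $p\mid q$, let $\mathcal V_p\subset\A^n_{\F_p}$ be closed, of degree at most $C$ and of codimension at least $c_p$. If $0<\tau\leq1$ and $B\geq q^\tau$, then
$$
\#\{\bm b\in(\Z\cap[1,B])^n:\ \bm b\bmod p\in\mathcal V_p\text{ for all }p\mid q\}\ll_{n,C,\epsilon}q^\epsilon B^n\prod_{p\mid q}p^{-\tau c_p}.
$$
\end{lem}

\begin{proof}
For $\bm b\in\mathcal V_p(\F_p)$, cut $\mathcal V_p$ successively by the hyperplanes $x_1=b_1,\dots,x_n=b_n$. Let $I_p$ be the set of steps at which the dimension does not drop. Then $|I_p|\geq c_p$. If $i\in I_p$, the hyperplane $x_i=b_i$ contains a component of the preceding intersection. By B\'ezout's inequality, this leaves at most $C$ values of $b_i$ modulo $p$ once $b_1,\dots,b_{i-1}$ are given.

There are $O(q^\epsilon)$ possible systems $(I_p)_{p\mid q}$. Fix one, and let $q_i$ be the product of the primes $p$ with $i\in I_p$. Given the earlier coordinates, the number of choices for $b_i$ is at most
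$$
C^{\omega(q)}(B/q_i+1)\ll q^\epsilon Bq_i^{-\tau}.
$$
The product over $i$ gives the stated bound.
\end{proof}

\section{Bounds for sums over norms}\label{sums}

We begin the proof of Theorem \ref{box}. Let $\mathcal B\subset\OO$ be the set of elements $\alpha_0+\bm x\cdot\bm\omega$ occurring in the sum, and call the sum $S$. We may assume that $q$ is large and that $H^d\geq q^\kappa$, since otherwise the trivial bound suffices. Put
\begin{equation}\label{AB}
B=\lceil q^{1/(2m)}\rceil,\qquad A=\lfloor H/B\rfloor.
\end{equation}
Then $A\gg Hq^{-1/(2m)}\geq q^{1/(4d)}$.

Let $\mathcal A$ be the set of elements $\bm x\cdot\bm\omega$ with $1\leq x_i\leq A$ which are coprime to $q$. For an ideal $\fe\mid q$, the condition $\bm x\cdot\bm\omega\in\fe$ defines a sublattice of $\Z^d$ of index $\N\fe$, because $q$ is coprime to the discriminant of $\bm\omega$. Such a sublattice has $A^d/\N\fe+O_d(A^{d-1})$ points in $[1,A]^d$. M\"obius inversion over $\fe$ now gives
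\begin{equation}\label{sizeA}
|\mathcal A|\gg q^{-\epsilon}A^d.
\end{equation}

Let $\mathcal B'=\{\alpha_0+\bm x\cdot\bm\omega:\ |x_i|\leq H\}$. It contains $\mathcal B-ab$ for all $a\in\mathcal A$ and all rational integers $1\leq b\leq B$. Hence
$$
S=\frac1{|\mathcal A|B}\sum_{a\in\mathcal A}\sum_{\alpha\in\mathcal B'}\sum_{\substack{1\leq b\leq B\\ \alpha+ab\in\mathcal B}}K(\N(\alpha+ab)).
$$
By convexity, $b$ runs over an interval depending on $\alpha$ and $a$. The indicator function of this interval has the form $\int_0^1\phi(t)e(bt)\,dt$ with $|\phi(t)|\leq\min(B,\|t\|^{-1})$, and this majorant is independent of $\alpha$ and $a$. So there is a real number $t$ for which
\begin{equation}\label{shifted}
S\ll\frac{\log q}{|\mathcal A|B}\sum_{P\in\cP(\Z/q\Z)}\nu(P)\bigg|\sum_{b=1}^Be(bt)K(P(b))\bigg|,
\end{equation}
where
$$
\nu(P)=\#\{(\alpha,a)\in\mathcal B'\times\mathcal A:\ \N(\alpha+aT)=P(T)\text{ in }(\Z/q\Z)[T]\}.
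$$
We claim that
\begin{equation}\label{nu}
\sum_P\nu(P)\ll(AH)^d,\qquad\sum_P\nu(P)^2\ll q^\epsilon(AH)^d.
\end{equation}

The first bound is clear. For the second, let $r=\alpha/a\in\OO/q\OO$. Then $\N(\alpha+aT)$ is $\N a$ times the characteristic polynomial of $-r$, so $P(-r)=0$. For $p\mid q$, the ring $\OO/p\OO$ is a product of at most $d$ fields. A given $P$ therefore arises from at most $d^{d\omega(q)}$ values of $r$, and Cauchy's inequality gives
$$
\sum_P\nu(P)^2\ll q^\epsilon\,\#\{(\alpha,\alpha',a,a')\in(\mathcal B')^2\times\mathcal A^2:\ \alpha a'\equiv\alpha'a\ (\mathrm{mod}\ q)\}.
$$
For fixed $a$ and $a'$ the congruence is linear. Subtracting one solution from all the others, we see that the count is at most the number of solutions of
$$
\beta a'-\beta'a=q\gamma,
$$
with $a,a'\in\mathcal A$, $\gamma\in\OO$, and $\beta,\beta'$ of the form $\bm x\cdot\bm\omega$ with $|x_i|\leq2H$. As $AH\leq q$, the conjugates of $\gamma$ are bounded, so $\gamma$ takes $O(1)$ values.

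If $\beta=0$, then $q\mid\beta'$, and there are $O(A^{2d})$ such solutions. If $\beta\neq0$, fix $\beta'$, $a$ and $\gamma$. The non-zero product $\beta a'$ is then known. It has $O(q^\epsilon)$ ideal divisors, and by the unit theorem each of them has $O((\log q)^{d-1})$ generators whose conjugates are all $O(q)$. This leaves $O(q^\epsilon)$ pairs $(\beta,a')$, and \eqref{nu} is proved.

We shall apply H\"older's inequality to \eqref{shifted}, together with the following mean value estimate.

\begin{prop}\label{moment}
Let $K$ be $c$-admissible modulo a squarefree integer $q$, and let $l=mD$. For every integer $B\geq q^{1/(2m)}$ and all complex numbers $\eta_b$ with $|\eta_b|\leq1$, we have
$$
\sum_{P\in\cP(\Z/q\Z)}\bigg|\sum_{b=1}^B\eta_bK(P(b))\bigg|^{2l}\ll_{c,d,m,\epsilon}q^{D/2+\epsilon}B^{2l}.
$$
\end{prop}

\subsection{Stratification of the complete sums}
Let $\cF$ be an admissible sheaf on $\A^1_{\F_p}$ of conductor at most $c$. For a finite extension $k/\F_p$ and $\bm b\in k^{2l}$, put
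$$
\Sigma(\bm b;k)=\sum_{P\in\cP(k)}\prod_{i=1}^lt_\cF(P(b_i);k)\,\overline{t_\cF(P(b_{i+l});k)}.
$$

\begin{lem}\label{strata}
For $1\leq j\leq D$ there is a closed subvariety $\mathcal V_j\subset\A^{2l}_{\F_p}$, of codimension at least $mj$ and of degree $O(1)$, such that
$$
\Sigma(\bm b;\F_p)\ll p^{(D+j-1)/2}\qquad(\bm b\in\F_p^{2l}\setminus\mathcal V_j(\F_p)).
$$
The implied constants depend only on $c$, $d$ and $m$.
\end{lem}

\begin{proof}
Expanding the powers on both sides gives the identity
$$
\sum_{\bm b\in k^{2l}}|\Sigma(\bm b;k)|^{2m}=\sum_{\bm P\in\cP(k)^{2m}}|\mathcal T(\bm P;k)|^{2l}.
$$
By Lemma \ref{onevariable}, the right-hand side is $\ll|k|^{mD+2l}+|k|^{2mD+l}$. The choice $l=mD$ makes the two terms equal, so
\begin{equation}\label{highmoment}
\sum_{\bm b\in k^{2l}}|\Sigma(\bm b;k)|^{2m}\ll_{p,\cF,d,m}|k|^{2l+mD}.
\end{equation}
Only the growth in $|k|$ will be used, so the dependence on $p$ does no harm. The passage from \eqref{highmoment} to a stratification is due to Xu \cite[Theorem 3.5]{Xu}, and its uniform version is \cite[Theorem 2.4]{FKMS}. We recall the argument.

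By the trace formula, $\Sigma$ is the trace function of a complex $M$ on $\A^{2l}$. It is the direct image with compact supports, along $\cP\times\A^{2l}\to\A^{2l}$, of a tensor product of pullbacks of $\cF$ and $\cF^\vee$ by polynomial maps of degree at most $D$. By \cite[Th\'eor\`eme 3.3.1]{Del}, $M$ is mixed with integral weights. Quantitative sheaf theory \cite[\S\S6--7]{QST} bounds the complexity of $M$ in terms of $c$, $d$ and $m$, with the following consequence: $\A^{2l}_{\F_p}$ is a disjoint union of $O(1)$ smooth connected locally closed subvarieties, whose closures have degree $O(1)$, and on each of which the cohomology sheaves of $M$ are lisse of total rank $O(1)$.

Let $Y$ be one of these strata, of dimension $s$. We may discard it unless it has an $\F_p$-point, in which case it is geometrically irreducible. Taking composition factors, we can write
$$
\Sigma(\bm b;k)=\sum_in_i\,t_{\cG_i}(\bm b;k)\qquad(\bm b\in Y(k))
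$$
for all $k$. Here the $\cG_i$ are pairwise non-isomorphic irreducible lisse sheaves on $Y$, each pure of integral weight, and the $n_i$ are non-zero integers with $\sum_i|n_i|\operatorname{rank}\cG_i\ll1$. If the sum is empty, we discard $Y$ as well. Otherwise let $w=w(Y)$ be the largest weight that occurs, so that $\Sigma(\bm b;\F_p)\ll p^{w/2}$ on $Y(\F_p)$.

Suppose that $\cG_i$ and $\cG_{i'}$ have weight $w$, and let $k_\nu$ have degree $\nu$ over $\F_p$. The trace formula and Deligne's theorem show that, as $\nu\to\infty$,
$$
|k_\nu|^{-s-w}\sum_{\bm b\in Y(k_\nu)}t_{\cG_i}(\bm b;k_\nu)\overline{t_{\cG_{i'}}(\bm b;k_\nu)}
$$
differs by $o(1)$ from the trace of the $\nu$-th power of Frobenius on the geometric coinvariants of the semisimple sheaf $\cG_i\otimes\cG_{i'}^\vee$. The eigenvalues there have modulus one. By Schur's lemma, the eigenvalue $1$ occurs once if $i=i'$ and does not occur otherwise. Terms of lower weight contribute $o(1)$. Hence the sequence
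$$
|k_\nu|^{-s-w}\sum_{\bm b\in Y(k_\nu)}|\Sigma(\bm b;k_\nu)|^2
$$
has Ces\`aro mean $\sum n_i^2\geq1$, the sum being over the $\cG_i$ of weight $w$. It exceeds $1/2$ for infinitely many $\nu$, and for those $\nu$ H\"older's inequality gives
$$
\sum_{\bm b\in Y(k_\nu)}|\Sigma(\bm b;k_\nu)|^{2m}\gg|k_\nu|^{s+mw}.
$$
Comparison with \eqref{highmoment} yields $2l-s\geq m(w-D)$. We take for $\mathcal V_j$ the union of the closures of the remaining strata with $w(Y)\geq D+j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
After expanding the power and using the Chinese remainder theorem, the left-hand side is at most
$$
\sum_{\bm b\in[1,B]^{2l}}\prod_{p\mid q}|\Sigma_p(\bm b)|,\qquad \Sigma_p(\bm b)=\sum_{P\in\cP(\F_p)}\prod_{i=1}^lK_p(P(b_i))\overline{K_p(P(b_{i+l}))}.
$$
By \eqref{admissible}, replacing $K_p$ with $t_{\cF_p}$ changes $\Sigma_p(\bm b)$ by $O(p^{D/2})$.

Let $\mathcal V_{p,j}$ be the varieties that Lemma \ref{strata} attaches to $\cF_p$, and put $\mathcal V_{p,0}=\A^{2l}$. Let $j_p=j_p(\bm b)$ be the largest $j\leq D$ with $\bm b\bmod p\in\mathcal V_{p,j}$. Then
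$$
\Sigma_p(\bm b)\ll p^{(D+j_p)/2},
$$
which is the trivial bound when $j_p=D$. By Lemma \ref{counting} with $\tau=1/(2m)$, a given system $(j_p)_{p\mid q}$ arises from
$$
\ll q^\epsilon B^{2l}\prod_{p\mid q}p^{-j_p/2}
$$
tuples $\bm b$. Each of the $O(q^\epsilon)$ systems therefore contributes $O(q^{D/2+\epsilon}B^{2l})$.
\end{proof}

\subsection{From boxes to ideals and proof of Theorems \ref{box} and \ref{twist}}
We apply H\"older's inequality to \eqref{shifted}, and insert \eqref{sizeA}, \eqref{nu} and Proposition \ref{moment}. This gives
\begin{align*}
S&\ll\frac{q^\epsilon}{A^dB}\Big(\sum_P\nu(P)\Big)^{1-\frac1l}\Big(\sum_P\nu(P)^2\Big)^{\frac1{2l}}\big(q^{D/2}B^{2l}\big)^{\frac1{2l}}\\
&\ll q^\epsilon H^d\left(\frac{q^{D/2}}{(AH)^d}\right)^{\frac1{2l}}.
\end{align*}
Since $A\gg Hq^{-1/(2m)}$, the last fraction is $\ll q^{2\kappa}/H^{2d}$. Theorem \ref{box} is proved.

We shall need it with smooth weights. For a smooth function $W$ on $\R^d$, let
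$$
\|W\|=\max_{|\bm\nu|\leq d}\ \sup_{\bm y}\,(1+|\bm y|)^{d+1}|\partial^{\bm\nu}W(\bm y)|.
$$

\begin{lem}\label{smooth}
Let $\bm\omega$, $q$, $K$ and $\alpha_0$ be as in Theorem \ref{box}. For every $H\geq1$ and $\bm x_0\in\R^d$, we have
$$
\sum_{\bm x\in\Z^d}K\big(\N(\alpha_0+\bm x\cdot\bm\omega)\big)W\Big(\frac{\bm x+\bm x_0}H\Big)\ll q^\epsilon\|W\|H^d\Big(\frac{q^\kappa}{H^d}+\frac{q^\kappa}{q^{d/2}}\Big)^{1/l}.
$$
\end{lem}

\begin{proof}
Divide $\Z^d$ into cubes of side $H'=\lfloor\min(H,q^{1/2})\rfloor$. On the cube with corner $\bm z$, partial summation in each coordinate and Theorem \ref{box} give the bound
$$
q^\epsilon\|W\|\Big(1+\frac{|\bm z+\bm x_0|}H\Big)^{-d-1}(H')^d\Big(\frac{q^\kappa}{(H')^d}\Big)^{1/l}.
$$
The factors depending on $\bm z$ add up to $O((H/H')^d)$.
\end{proof}

Next we express sums over ideals as sums over lattices. For $Z\geq2$, let $V$ be a smooth function with $0\leq V\leq1$, supported in $[1/Z,1+1/Z]$, equal to $1$ on $[2/Z,1]$, and satisfying $V^{(j)}\ll_jZ^j$. From now on $\bm\omega$ is a $\Z$-basis of $\OO$. Choose integral ideals $\fc$, coprime to $\ff$, representing the ideal classes, and set
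$$
R=\Delta\,\N\ff\prod_\fc\N\fc.
$$
The letter $C$ denotes a constant $\geq1$ depending only on $d$.

\begin{lem}\label{unfold}
Let $q$ be squarefree, and write $q=q_0q'$ with $q_0=(q,R)$. Let $g_0$ and $g$ be functions on $\Z$ of periods $q_0$ and $q'$. For any $X>0$, the sum
$$
\sum_n\lambda_\xi(n)g_0(n)g(n)V(n/X)
$$
is a linear combination, with coefficients $O(\max|g_0|)$, of $O(1)$ sums
\begin{equation}\label{lattice}
\sum_{\bm x\in\Z^d}g\big(u\N(\bm x\cdot\bm\omega)\big)W\Big(\frac{\bm x+\bm x_0}{X^{1/d}}\Big).
\end{equation}
Here $(u,q')=1$ and $\bm x_0\in q'R^{-2}\Z^d$. The function $W$ is smooth and supported in a fixed ball, and its derivatives of order at most $d+1$ are $O(Z^C)$.
\end{lem}

\begin{proof}
For non-zero $\alpha\in\OO$ we have $\xi(\alpha\OO)=\xi_{\ff}(\alpha)\xi_\infty(\alpha)$, where $\xi_\ff$ is periodic modulo $\ff$ and $\xi_\infty$ is a unitary character of $(F\otimes\R)^\times$. By the unit theorem, $\OO^\times$ is discrete and cocompact in $(F\otimes\R)^\times/\R_{>0}$. There is thus a smooth compactly supported function $\psi$ on this quotient with $\sum_{\varepsilon\in\OO^\times}\psi(\varepsilon\alpha)=1$ for all $\alpha$. Writing $\fa\fc=\alpha\OO$, we find that our sum equals
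$$
\sum_\fc\overline{\xi(\fc)}\sum_{0\neq\alpha\in\fc}\xi_\ff(\alpha)\,(g_0g)\Big(\frac{|\N\alpha|}{\N\fc}\Big)\,\xi_\infty(\alpha)\psi(\alpha)V\Big(\frac{|\N\alpha|}{X\N\fc}\Big).
$$

We split the inner sum according to the sign of $\N\alpha$ and the class of $\alpha$ modulo $R^2$. On each part, $\xi_\ff(\alpha)$ and $g_0(|\N\alpha|/\N\fc)$ are constant. As $(q',R)=1$, each class has a representative divisible by $q'$. Its elements are then $\alpha=R^2(\bm x+\bm x_0)\cdot\bm\omega$ with $\bm x\in\Z^d$, and
$$
|\N\alpha|/\N\fc\equiv\pm R^{2d}(\N\fc)^{-1}\N(\bm x\cdot\bm\omega)\pmod{q'}.
$$
Up to the unimodular constant $\xi_\infty(X^{1/d})$, the last three factors, restricted to the chosen sign, form a smooth function of $\alpha/X^{1/d}$. On its support, every conjugate of $\alpha/X^{1/d}$ is $\gg Z^{-1/d}$ and $\ll1$ in absolute value. This gives the required bounds for its derivatives.
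\end{proof}

To prove Theorem \ref{twist}, choose $m$ so large that $\kappa<d/2$ and $\kappa<(d+1)/4+\epsilon/2$. Apply Lemma \ref{unfold} with $g_0g=K$, and then Lemma \ref{smooth} modulo $q'\geq q/R$ with $H=X^{1/d}$. For some $\delta_0=\delta_0(d,\epsilon)>0$, we obtain
$$
\sum_n\lambda_\xi(n)K(n)V(n/X)\ll Z^CXq^{-\delta_0}.
$$
By Weber's theorem, the number of ideals of norm at most $x$ is a constant times $x$, up to an error $O(x^{1-1/d})$. Removing $V$ therefore costs
$$
\ll\max|K|\cdot\big(X/Z+X^{1-1/d}\big).
$$
The choice $Z=2q^{\delta_0/(C+1)}$ completes the proof.

\section{Proof of Theorem \ref{main}}\label{proofmain}

Let $d\geq4$. For a prime $p$, define
$$
f_p(n)=\frac1{p-1}\sum_{\substack{\chi\ (\mathrm{mod}\ p)\\ \chi\neq\chi_0}}\chi(n)=\bm 1_{n\equiv1\ (\mathrm{mod}\ p)}-\frac{\bm 1_{p\nmid n}}{p-1},
$$
and put $f_q=\prod_{p\mid q}f_p$ for squarefree $q$. If $\bar a$ is the inverse of $a$ modulo $q$, then
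$$
\bm 1_{n\equiv a\ (\mathrm{mod}\ q)}-\frac{\bm 1_{(n,q)=1}}{\varphi(q)}=\sum_{\substack{q_1q_2=q\\ q_1>1}}f_{q_1}(\bar an)\frac{\bm 1_{(n,q_2)=1}}{\varphi(q_2)}.
$$

We insert the weight $V(n/X)$ in both sums defining $E(X,q,a)$, where $2\leq Z\leq X/q$. Let $\epsilon'>0$ be arbitrary. Since $\lambda_\xi(n)\ll n^{\epsilon'}$, the resulting error is $O(X^{1+\epsilon'}/(qZ))$. We detect the condition $(\N\fa,q_2)=1$ with the M\"obius function of $F$. This leads to
\begin{equation}\label{decomposition}
E(X,q,a)=\sum_{\substack{q_1q_2=q\\ q_1>1}}\sum_{\fe\mid q_2}\frac{\mu(\fe)\xi(\fe)}{\varphi(q_2)}\,S_V\Big(\frac X{\N\fe};q_1,\bar a\N\fe\Big)+O\Big(\frac{X^{1+\epsilon'}}{qZ}\Big),
\end{equation}
where
$$
S_V(Y;q,u)=\sum_n\lambda_\xi(n)f_q(un)V(n/Y).
$$

\subsection{Poisson summation}
We first compute a Fourier transform. Let $p\nmid\Delta$, so that $\OO/p\OO$ is a product of finite fields, and let $\chi$ be a non-trivial character modulo $p$ with Gauss sum $\tau(\chi)$. The Hasse--Davenport relation, applied in each of these fields, gives
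$$
\sum_{v\in\OO/p\OO}\chi(\N v)e_p(\Tr(vy))=\pm\,\tau(\chi)^d\,\overline\chi(\N y),
$$
with a sign depending only on $F$ and $p$. This holds for every $y\in\OO/p\OO$. Indeed, $\chi\circ\N$ is non-trivial on each factor, so both sides vanish when $y$ is not invertible.

We now sum over $\chi\neq\chi_0$ and recall that $\tau(\chi_0)=-1$. For $p\nmid u$, we get
\begin{multline}\label{fourier}
\sum_{v\in\OO/p\OO}f_p(u\N v)e_p(\Tr(vy))\\
=\pm\,p^{\frac{d-1}2}\left(\Kl_d(\bar u\N y;p)-\frac{(-1)^d\,\bm 1_{p\nmid\N y}}{(p-1)p^{(d-1)/2}}\right).
\end{multline}
The second term in parentheses is at most $2p^{-(d+1)/2}$ in absolute value, which is allowed by \eqref{admissible}.

\begin{prop}\label{dual}
Let $q>1$ be squarefree and coprime to $\Delta\N\ff$, and let $(u,q)=1$. For every $Y>0$, we have
$$
S_V(Y;q,u)\ll Z^Cq^{\frac{d-1}2+\epsilon}\left(\frac{Y+q^{d/2}}{q^{d-\kappa}}\right)^{1/l}.
$$
\end{prop}

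\begin{proof}
We apply Lemma \ref{unfold} to the factorization $f_q=f_{q_0}f_{q'}$. We may assume that $q'>1$: this can fail only for the finitely many divisors $q$ of $R$, and for each of them we may instead choose class representatives coprime to $q\ff$. Since $q'\asymp q$, we rename $q'$ as $q$. It remains to bound \eqref{lattice} with $g=f_q$ and $X=Y$, where now $q>1$ and $(q,R)=1$.

Put $H=q/Y^{1/d}$. Poisson summation in each residue class modulo $q$ shows that \eqref{lattice} equals
$$
H^{-d}\sum_{\bm h\in\Z^d}e\Big(\frac{\bm h\cdot\bm x_0}q\Big)\widehat W\Big(\frac{\bm h}H\Big)\sum_{\bm v\ (\mathrm{mod}\ q)}f_q\big(u\N(\bm v\cdot\bm\omega)\big)e_q(\bm h\cdot\bm v).
$$
Integration by parts gives $\|\widehat W\|\ll Z^C$.

Let $\bm\omega^*$ be the basis dual to $\bm\omega$ for the trace form. As $\Delta\mid R$, the element $\beta=R\,\bm h\cdot\bm\omega^*$ lies in $\OO$, and
$$
R\,\bm h\cdot\bm v=\Tr\big(\beta\,(\bm v\cdot\bm\omega)\big).
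$$
By the Chinese remainder theorem and \eqref{fourier}, the sum over $\bm v$ is $\pm q^{(d-1)/2}K(\N\beta)$. Here the sign and the function $K$ are independent of $\bm h$, and $K$ is $(d+3)$-admissible modulo $q$. Also $K(0)=0$, because $q>1$. Thus \eqref{lattice} is equal to
\begin{equation}\label{dualsum}
\pm\,q^{\frac{d-1}2}H^{-d}\sum_{\bm h\in\Z^d}e\Big(\frac{\bm h\cdot\bm x_0}q\Big)K\big(\N(R\,\bm h\cdot\bm\omega^*)\big)\widehat W\Big(\frac{\bm h}H\Big).
\end{equation}

If $H<1$, the sum over $\bm h$ is
$$
\ll q^\epsilon Z^C\sum_{\bm h\neq0}(H/|\bm h|)^{d+1}\ll q^\epsilon Z^CH^d.
$$
This is sufficient, since $Y>q^d$ in this case.

If $H\geq1$, we split $\bm h$ into classes modulo $R^2$. The exponential factor is constant on each class, because $\bm x_0\in qR^{-2}\Z^d$. We then apply Lemma \ref{smooth} with the basis $R^3\bm\omega^*$, whose discriminant $\pm R^{6d}/\Delta$ is coprime to $q$. It bounds \eqref{dualsum} by
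$$
Z^Cq^{\frac{d-1}2+\epsilon}\Big(\frac{q^\kappa}{H^d}+\frac{q^\kappa}{q^{d/2}}\Big)^{1/l},
$$
and the proposition follows on substituting $H^d=q^d/Y$.
\end{proof}

We can now finish the proof. In the notation \eqref{parameters}, definition \eqref{theta} reads
$$
\frac1\theta=\frac{d+1}2-\frac{(d-1)/2-\kappa}{l-1},
$$
or equivalently
\begin{equation}\label{exponent}
\Big(1-\frac1l\Big)\frac1\theta=\frac{d+1}2-\frac{d-\kappa}l.
\end{equation}
In particular $1/\theta>d/2\geq2$. Let $q\leq X^{\theta-\epsilon}$, where we may suppose that $\epsilon<\theta$ and that $X$ is large. Then $q^{d/2}\leq X$.

The bound of Proposition \ref{dual} increases with the length and with the modulus. The sum in \eqref{decomposition} has $O(X^{\epsilon'})$ terms. Using \eqref{exponent}, we deduce that
\begin{align*}
E(X,q,a)&\ll X^{2\epsilon'}\left(Z^Cq^{\frac{d-1}2}\Big(\frac X{q^{d-\kappa}}\Big)^{1/l}+\frac X{qZ}\right)\\
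&=\frac{X^{1+2\epsilon'}}q\left(Z^C\Big(\frac{q^{1/\theta}}X\Big)^{1-1/l}+\frac1Z\right)\\
&\leq\frac{X^{1+2\epsilon'}}q\left(Z^CX^{-\epsilon}+\frac1Z\right).
\end{align*}
Take $Z=X^{\epsilon/(C+1)}$, which is at most $X^{1/2}\leq X/q$, and $\epsilon'=\epsilon/(4C+4)$. Theorem \ref{main} follows with $\delta=\epsilon/(2C+2)$.

\begin{thebibliography}{99}

\bibitem{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton Univ. Press, 1989.

\bibitem{BFW} O. Balkanova, D. Frolenkov and H. Wu, \emph{On Weyl's subconvex bound for cube-free Hecke characters: totally real case}, arXiv:2108.12283.

\bibitem{DL} H. Davenport and D. J. Lewis, \emph{Character sums and primitive roots in finite fields}, Rend. Circ. Mat. Palermo (2) \textbf{12} (1963).

\bibitem{Del} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52} (1980).

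\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with trace functions}, arXiv:2511.09459.

\bibitem{FM} \'E. Fouvry and Ph. Michel, \emph{Sur certaines sommes d'exponentielles sur les nombres premiers}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998).

\bibitem{FI} J. B. Friedlander and H. Iwaniec, \emph{Incomplete Kloosterman sums and a divisor problem}, Ann. of Math. (2) \textbf{121} (1985).

\bibitem{GKM} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. 116, Princeton Univ. Press, 1988.

\bibitem{ESDE} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem{Kon} S. V. Konyagin, \emph{Estimates of character sums in finite fields}, Math. Notes \textbf{88} (2010).

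\bibitem{KLM} E. Kowalski, Y. Lin and Ph. Michel, \emph{Rankin--Selberg coefficients in large arithmetic progressions}, arXiv:2304.08231.

\bibitem{KLMS} E. Kowalski, Y. Lin, Ph. Michel and W. Sawin, \emph{Periodic twists of $\mathrm{GL}_3$-automorphic forms}, Forum Math. Sigma \textbf{8} (2020).

\bibitem{KMS} E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. (2) \textbf{186} (2017).

\bibitem{LMS} Y. Lin, Ph. Michel and W. Sawin, \emph{Algebraic twists of $\mathrm{GL}_3\times\mathrm{GL}_2$ $L$-functions}, Amer. J. Math. \textbf{145} (2023).

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Nel} P. D. Nelson, \emph{Eisenstein series and the cubic moment for $\mathrm{PGL}_2$}, arXiv:1911.06310.

\bibitem{Nun} R. M. Nunes, \emph{Squarefree numbers in large arithmetic progressions}, arXiv preprint, 2016.

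\bibitem{PX} L. B. Pierce and J. Xu, \emph{Burgess bounds for short character sums evaluated at forms}, Algebra Number Theory \textbf{14} (2020).

\bibitem{QST} W. Sawin, A. Forey, J. Fres\'an and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem{Xu} J. Xu, \emph{Stratification for multiplicative character sums}, Int. Math. Res. Not. (2020), arXiv:1709.01663.

\bibitem{Zhu} T. Zhu, \emph{Rankin--Selberg coefficients in arithmetic progressions modulo prime powers}, arXiv:2605.05766.

\end{thebibliography}

\end{document}
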